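\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Vol}{Vol}

\title[Type I ancient Yamabe flows]{Type I ancient compact solutions of the Yamabe flow: tips, speeds and volume growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study type I ancient solutions of the Yamabe flow on $S^n$, with no assumption of symmetry or on the sign of the curvature. Those with finitely many tips are classified up to a bounded conformal factor: any two or more points can be the tips, each tip can follow any bi-Lipschitz law of motion, and nothing else occurs. We also determine all possible blow-up sets, prescribe the motion along any of them, and find all possible growth rates of the volume.
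\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed manifold of dimension $n\ge3$. Hamilton's \emph{Yamabe flow}
\begin{equation}\label{YF}
\partial_t g=-R\,g
\end{equation}
deforms a metric within its conformal class. In this paper $M=S^n$ and $g(t)$ is always conformal to the round metric. Every such solution vanishes at a finite time and becomes round as it does so \cite{Ye,dPS}. Set $a=\frac{n-2}2$ and $p=\frac{n+2}{n-2}$, fix $T\in\R$, and write
\[
g(t)=\tfrac{4(n-1)}{n-2}\,(T-t)\,u^{p-1}g_{S^n},\qquad \tau=-\tfrac p{p-1}\log(T-t).
\]
Then \eqref{YF} becomes
\begin{equation}\label{eqS}
(u^p)_\tau=-Lu+u^p,\qquad L=-\Delta_{S^n}+\tfrac{n(n-2)}4 .
\end{equation}
After stereographic projection the conformal factor, still called $u$, solves
\begin{equation}\label{eqR}
(u^p)_\tau=\Delta u+u^p\qquad\text{on }\R^n .
\end{equation}
We call $\rho=u^{-1/a}$ the \emph{scale function}. The notation $A\asymp B$ means that $A/B$ lies between two positive constants.

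\begin{defn}[Type I solutions and their blow-up sets]
A solution is \emph{ancient} if it is defined for all sufficiently negative $t$. It is of \emph{type I} if $|t|\max|\mathrm{Rm}|$ stays bounded as $t\to-\infty$, and of \emph{type II} otherwise. Its \emph{blow-up set} is
\[
K=\{x\in S^n:\ \liminf_{\tau\to-\infty}\rho(x,\tau)=0\}.
\]
The points of $K$ are called \emph{tips}.
\end{defn}

Changing $T$ changes $\tau$ and $\log\rho$ by $o(1)$ as $t\to-\infty$, so our results do not depend on $T$.

The \emph{contracting spheres} are of type I, with $K=\emptyset$. The \emph{King solutions} \cite{King} are of type I and have two tips. Daskalopoulos, del Pino, King and Sesum \cite{DDKS} joined two traveling waves of speeds $\lambda,\lambda'>1$ and obtained a four parameter family of type I solutions. Their tips are the two poles, where $\rho\asymp e^{\lambda\tau/a}$ and $\rho\asymp e^{\lambda'\tau/a}$. They added a fifth parameter in \cite{DDKS2}; see also Hsu \cite{Hsu}. All these examples are rotationally symmetric.

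Type II solutions were constructed by Daskalopoulos, del Pino and Sesum \cite{DDS} and, without rotational symmetry, by Chen, Kim and Musso \cite{CKM1,CKM2}. It is also shown in \cite{CKM2} that $|t|^{-n/2}\Vol(g(t))\to\infty$ for every type I solution which is not round.

These results leave open where the tips of a type I solution can lie and how they can move. Recall that the \emph{Assouad dimension} $\dim_AK$ is the infimum of those $\alpha$ for which there is $C$ such that every set $K\cap B(x,R)$ can be covered by $C(R/R')^\alpha$ balls of radius $R'$, for all $0<R'\le R$.

\begin{defn}
A closed set $K\subset S^n$ is \emph{admissible} if it has at least two points and $\dim_AK<\frac{n-2}2$. A \emph{tip function} is a positive, locally Lipschitz function $r$ on $S^n\times(-\infty,0]$ such that, for some $\Lambda\ge1$,
\[
|\nabla r|\le\Lambda,\qquad \Lambda^{-1}\le\partial_\tau\log r\le\Lambda .
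\]
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
Let $n\ge3$.
\begin{enumerate}
\item[(i)] For every admissible set $K$ and every tip function $r$ there is a type I ancient solution on $S^n$ with
\begin{equation}\label{profile}
\rho(x,\tau)\asymp\dist(x,K)+r(x,\tau)\qquad\text{for all }x\in S^n,\ \tau\ll0 .
\end{equation}
\item[(ii)] Conversely, every type I ancient solution other than the contracting spheres has an admissible blow-up set $K$. If $K$ is finite, then \eqref{profile} holds for some tip function $r$. If $K$ is infinite, this is so if and only if there are $c,C>0$ with
\begin{equation}\label{nowait}
\rho(\xi,\tau-s)\le Ce^{-cs}\rho(\xi,\tau)\qquad\text{for all }\xi\in K,\ s\ge0,\ \tau\ll0 .
\end{equation}
\end{enumerate}
\end{thm}

Call two solutions equivalent if $g_1(t)\asymp g_2(t)$ as $t\to-\infty$. By Theorem \ref{main}, the classes of non-round type I solutions with finitely many tips correspond exactly to the following data: $k\ge2$ distinct points $\xi_j$, and $k$ increasing bi-Lipschitz functions $\log r(\xi_j,\tau)$, taken modulo bounded functions. The solutions of \cite{DDKS,DDKS2} have $k=2$ and two linear functions of slope greater than $1/a$. In general the speeds can be arbitrarily small, and they can oscillate forever. The set $K$ can also be a Cantor set or, when $n\ge5$, a curve, with a speed that varies along it.

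For the volume we obtain a complete answer among all type I solutions.

\begin{thm}\label{vol}
Let $f$ be a positive function. There is a type I ancient solution on $S^n$ with
\[
\Vol(g(t))\asymp|t|^{n/2}f(\log|t|)\qquad\text{as }t\to-\infty
\]
if and only if $f$ is comparable near $+\infty$ to a positive nondecreasing convex function $f_1$ with $f_1'\le Cf_1$. The function $f$ is bounded exactly for the contracting spheres. It grows linearly exactly when $K$ is finite and nonempty.
\end{thm}

We make no uniqueness claim within an equivalence class. For infinite $K$ we do not decide whether \eqref{nowait} can fail; a weaker form of it always holds, by Theorem \ref{geom}.

The \emph{organization} of the paper is this. In Section \ref{sec-steady} we construct a steady state which is singular on $K$ and consists of weakly coupled bubbles. In Section \ref{sec-flow} we make each bubble disappear near a prescribed time, which proves Theorem \ref{main}(i). Section \ref{sec-geom} treats arbitrary type I solutions and completes both proofs.

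\begin{remark}[Origin of the methods]
Building singular Yamabe metrics from balanced trees of bubbles is an idea of Schoen \cite{Sch}. See Mazzeo and Pacard \cite{MP} for unions of submanifolds, and W. Li and H. Zhang \cite{LZ} for general closed sets of small dimension. We need uniform two-sided bounds and a decomposition into bubbles, so we give a full construction. Topological shooting for the amplitudes of finitely many bubbles is used in \cite{CKM2}, as is the gradient bound from the Schouten tensor. Reflection arguments for the Yamabe flow go back to Ye \cite{Ye}; we use them in the form of moving spheres \cite{LiZhu}. Lemma \ref{morrey} is the estimate of Herrero and Pierre \cite{HP}. The link between integrals of the distance function and $\dim_A$ comes from \cite{Ai,LT}.
\end{remark}

\section{The construction of the backward limit}\label{sec-steady}

Fix an admissible set $K$ and a number $\alpha\in(\dim_AK,a)$. M\"obius maps are bi-Lipschitz on $S^n$, so we may assume that $0\in K\subset\R^n$ and $\diam K=1$. Put $\Omega=\R^n\setminus K$, $d=\dist(\cdot,K)$ and $G=(-\Delta)^{-1}$.

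The construction depends on a large integer $\ell$. Constants $c,C>0$ never depend on $\ell$. The letter $\delta$ stands for a quantity $Ce^{-c\ell}$, which may change from line to line.

In this section and the next, $t$ is the height in the hyperbolic half-space $\HH=\{z=(y,t):y\in\R^n,\ t>0\}$. The distance $\varrho$ of $\HH$ satisfies
\begin{equation}\label{cosh}
2\cosh\varrho(z,z')=\frac{t^2+t'^2+|y-y'|^2}{tt'} .
\end{equation}
The \emph{bubble} with center $z$ is the solution
\[
U_z(x)=k_n\Big(\frac t{t^2+|x-y|^2}\Big)^a,\qquad k_n=(n(n-2))^{a/2},
\]
of $-\Delta U=U^p$. We write $U_i=U_{z_i}$.

\begin{thm}\label{steady}
For all large $\ell$ there are countably many centers $z_i=(y_i,t_i)$ and a solution $V$ of $-\Delta V=V^p$ in $\Omega$ such that:
\begin{enumerate}
\item[(a)] $\varrho(z_i,z_j)\ge\ell/4$ for $i\ne j$, and each $z_i$ is within distance $C$ of $K\times(0,1]$;
\item[(b)] each point of $K\times(0,1]$ is within distance $C\ell^5$ of a center;
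\item[(c)] $|V-\sum_iU_i|\le\delta\sum_iU_i$.
\end{enumerate}
\end{thm}

Lifted to $S^n$, the function $V$ is bounded near $\infty$ by (c), and hence smooth there.

\subsection{Potential estimates}
The covering property of $K$ gives, for $0<t\le R$ and $0\le b<n-\alpha$,
\begin{equation}\label{tube}
|B(x,R)\cap\{d<t\}|\le CR^\alpha t^{n-\alpha},\qquad \int_{B(x,R)}d^{-b}\le C_bR^{n-b}.
\end{equation}
These bounds are invariant under similarities. For $x\in\Omega$ put $\hat x=(x,d(x))$. These points, and all the centers we consider, lie in a fixed set $\mathcal H=\{(y,t):d(y)\le Ct\}$. By \eqref{cosh},
\begin{equation}\label{omega}
\omega_z(x):=d(x)^aU_z(x)\asymp e^{-a\varrho(\hat x,z)}\qquad\text{for }z\in\mathcal H .
\end{equation}

Let $\{z_j\}\subset\mathcal H$ be $1$-separated and let $z=(y,t)\in\mathcal H$. If $\varrho(z,z_j)\le R$ and $t_j\asymp e^{-k}t$, then $|k|\le R+C$ and $|y-y_j|\le Ce^{(R+k)/2}t_j$. For each integer $k$ there are at most $Ce^{\alpha(R+k)/2}$ such points, so there are at most $Ce^{\alpha R}$ in all. Therefore
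\begin{equation}\label{count}
\sum_{\varrho(z,z_j)\ge R}e^{-b\varrho(z,z_j)}\le C_be^{-(b-\alpha)R}\qquad\text{for }b>\alpha,\ R\ge0 .
\end{equation}

\begin{lem}\label{pot}
\begin{enumerate}
\item[(i)] Let $0\le b<a-\alpha$. If $w>0$ and $w(y)\le e^{b\varrho(\hat x,\hat y)}w(x)$ for $x,y\in\Omega$, then $G(d^{-a-2}w)\asymp d^{-a}w$.
\item[(ii)] If $d_1\ge d$ is positive and $2$-Lipschitz, then $G(d_1^{-a-2})\asymp d_1^{-a}$.
\item[(iii)] If $z\in\mathcal H$ and $0<b\le p-1$, then $G(\omega_z^{1+b}d^{-a-2})\le C_bU_z$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The ball $B(x,d(x)/2)$ contributes an amount comparable to $d(x)^{-a}w(x)$. On a shell $|x-y|\asymp R\ge d(x)/2$ we have $e^{\varrho(\hat x,\hat y)}\le CR^2/(d(x)d(y))$. Since $a+2+b<n-\alpha$, \eqref{tube} bounds the contribution of the shell by $Cw(x)d(x)^{-b}R^{b-a}$. Now sum over dyadic $R$.

(ii) Argue in the same way, with $b=0$ and the ball $B(x,d_1(x)/4)$.

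(iii) Normalize $z=(0,1)$. The integrand is comparable to $(1+|x|)^{-2a(1+b)}d^{ab-2}$, and $0\le2-ab<2$. By \eqref{tube}, its part on the shell $1+|x|\asymp R$ has mass at most $CR^{-ab}$ and potential at most $CR^{-2a-ab}$. This potential is therefore at most $CR^{-ab}(R+|x|)^{-2a}$. Sum over dyadic $R\ge1$.
\end{proof}

\subsection{Reduction to a balance of forces}
Let $\{z_i\}$ be any family satisfying (a). Write
\[
\sigma=\sum_iU_i,\qquad\omega_i=\omega_{z_i},\qquad\varrho_i(x)=\varrho(\hat x,z_i),\qquad\Omega_i=\{\varrho_i\le c_1\ell\}.
\]
By \eqref{omega} and \eqref{count} we can fix $c_1>0$ so small that the compact sets $\Omega_i\subset\Omega$ are disjoint and
\begin{equation}\label{zone}
\sum_{j\ne i}U_j\le\delta U_i\ \text{ in }\Omega_i,\qquad\omega_i\le\delta\ \text{ outside }\Omega_i .
\end{equation}
Fix $q_0\in(\alpha/a,1)$ and put $q=q_0+p(1-q_0)\in(1,p)$. Since $\sum\omega_j^{q_0}\le C$, H\"older's inequality gives, for sums over any set of indices,
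\begin{equation}\label{holder}
\Big(\sum\omega_j\Big)^p\le C\sum\omega_j^q .
\end{equation}
Set $\chi_i=\omega_i^q/\sum_j\omega_j^q$ and $E_i=\omega_i^{(1+q)/2}d^{-a-2}$. Then $GE_i\le CU_i$ by Lemma \ref{pot}(iii), $\chi_i=1+O(\delta)$ in $\Omega_i$, and
\begin{equation}\label{Ei}
U_i^p+\chi_i\sigma^p\le C\omega_i^qd^{-a-2}\le
\begin{cases}CE_i&\text{in }\Omega_i,\\ \delta E_i&\text{outside }\Omega_i.\end{cases}
\end{equation}

Let $Z_i=t\,\partial_{(y,t)}U_z|_{z=z_i}$, a function with values in $\R^{n+1}$. By \eqref{tube} there is $c_0>0$ such that $\omega_i\ge2c_0$ on at least half of $B(y_i,t_i)$. Put
\[
\zeta_i=(\omega_i-c_0)_+U_i^{p-1}Z_i .
\]
This function is supported in $\{\varrho_i\le C\}$, and the matrices $\int\zeta_i\otimes Z_i$ are uniformly positive definite.

The metric $U_i^{p-1}dx^2$ is a round sphere of fixed radius, which we call $S_i$. If we use it as the background metric, then $U_i\equiv1$ and $G=(1-\Delta)^{-1}$. The two lowest eigenvalues of $1-\Delta$ are $1$ and $p$, and the eigenspace of $p$ is spanned by the components of $Z_i$.

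\begin{lem}[Solving modulo multipliers]\label{LS}
There are $u\in C^2(\Omega)$ and $\mu_i=\mathbf c_i\cdot\zeta_i$, with $|\mathbf c_i|\le\delta$, such that
\[
u=G\Big(u^p+\sum_i\mu_i\Big),\qquad|u-\sigma|\le\delta\sigma .
\]
\end{lem}

\begin{proof}
Given $h$ with $|h|\le E_i$, consider the linear problem
\[
\varphi U_i=G(pU_i^p\varphi+h+\mathbf c\cdot\zeta_i),\qquad\int\varphi U_i^pZ_i=0 .
\]
By the Fredholm alternative in $L^\infty(S_i)$, it is solvable exactly when $\int(h+\mathbf c\cdot\zeta_i)Z_i=0$. This determines $\mathbf c$, and then $\varphi$, with $|\mathbf c|+\|\varphi\|_\infty\le C$.

We look for $u=\sum(1+\varphi_i)U_i$, where $\varphi_i$ solves this problem with
\[
h=h_i(\varphi)=\chi_iu^p-(1+p\varphi_i)U_i^p .
\]
Let $\|\varphi\|=\sup_i\|\varphi_i\|_\infty$. For $\|\varphi\|,\|\varphi'\|\le\epsilon\le\frac12$, \eqref{zone} and \eqref{Ei} give
\[
|h_i(0)|\le\delta E_i,\qquad|h_i(\varphi)-h_i(\varphi')|\le(C\epsilon+\delta)\|\varphi-\varphi'\|E_i .
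\]
For a small fixed $\epsilon$, the contraction principle gives a unique solution with $\|\varphi\|\le\epsilon$. It satisfies $\|\varphi\|+\sup|\mathbf c_i|\le\delta$. It remains to sum the identities $(1+\varphi_i)U_i=G(\chi_iu^p+\mu_i)$.
\end{proof}

A Killing field $X$ of $\HH$ induces a conformal field on the boundary. The latter acts on conformal factors by $D_Xu=X\cdot\nabla u+\frac{\Div X}{p+1}u$. Define
\[
m_i(X)=c_*^{-1}\int\mu_i\,D_Xu,\qquad c_*=2a^2k_n^2|S^{n-1}| .
\]

\begin{lem}[The force on a bubble]\label{force}
Let $\nu_{ij}$ be the unit vector at $z_i$ pointing to $z_j$. If $|X|+|\nabla X|\le C$ at $z_i$, then
\[
m_i(X)=\sum_{j\ne i}e^{-a\varrho(z_i,z_j)}\big(\langle X(z_i),\nu_{ij}\rangle+O(\delta)\big).
\]
If $m_i$ vanishes on $n+1$ such fields whose values at $z_i$ are uniformly linearly independent, then $\mu_i=0$.
\end{lem}

\begin{proof}
We have $D_XU_i=-\langle X,\nabla_zU_z\rangle|_{z=z_i}$. Move $z_i,z_j$ to $(0,1),(0,t)$, where $t=e^{-\varrho(z_i,z_j)}$. For a bounded Lipschitz function $h$ we have $\int U_j^ph=t^a\big(2ak_n|S^{n-1}|h(0)+O(t)\big)$. Also $\nabla_zU_z(0)=ak_n\nu_{ij}$ at $z_i$. Hence
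\begin{equation}\label{pair}
\int U_j^pU_i\le Ct^a,\qquad-\int U_j^pD_XU_i=c_*t^a\big(\langle X,\nu_{ij}\rangle+O(t)\big).
\end{equation}
Let $\epsilon_i=\sum_{j\ne i}e^{-a\varrho(z_i,z_j)}$, so that $\epsilon_i\le\delta$. Since $\int E_jU_i=\int U_i^p\,GE_j$, we get
\begin{equation}\label{Esum}
\sum_{j\ne i}\int E_jU_i\le C\epsilon_i .
\end{equation}

We now work on $S_i$, where $X$ is bounded in $C^2$. Put
\[
f=u^p+\sum_j\mu_j\in L^1,\qquad A=\{u<2U_i\},\qquad u_A=G(1_Af).
\]
The set $A$ contains $\Omega_i$ and is disjoint from every other $\Omega_j$. The conformal covariance of $G$ gives $\int f_1D_XGf_2=-\int f_2D_XGf_1$ for smooth $f_1,f_2$. The kernel of $D_XG$ is integrable, so this extends to $f_1\in L^\infty$ and $f_2\in L^1$. Consequently
\begin{equation}\label{split}
c_*m_i(X)=-\int_{A^c}f\,D_Xu_A-\int_Au^pD_Xu .
\end{equation}

The function $1_Af-U_i^p$ is bounded, and it is $O(\delta)$ on $\Omega_i$. By \eqref{Ei}, the complement of $\Omega_i$ has measure at most $\delta$. So $\|1_Af-U_i^p\|_{L^{n+1}}\le\delta$, and hence $\|u_A-U_i\|_{C^1}\le\delta$.

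Let $\sigma'=\sigma-U_i$. On $A^c$ we have $\sigma'\ge U_i/2$, and so $u\le C\sigma'$. Using \eqref{zone} on the sets $\Omega_j$ with $j\ne i$, \eqref{holder} elsewhere, and \eqref{Ei}, we find
\[
\Big|1_{A^c}f-\sum_{j\ne i}U_j^p\Big|\le\delta\sum_{j\ne i}E_j .
\]
By \eqref{pair} and \eqref{Esum}, the first term in \eqref{split} has the asserted expansion.

For the second term, note that $(p+1)u^pD_Xu=\Div(u^{p+1}X)$ and that $\min(u,2)^{p+1}\in W^{1,1}(S_i)$. The divergence theorem gives $|\int_Au^pD_Xu|\le C|A^c|$. Now $\sigma'$ is the potential of a function of mass at most $C\epsilon_i$. The weak type inequality for $G$ therefore gives $|A^c|\le C\epsilon_i^{n/(n-2)}\le\delta\epsilon_i$. This proves the expansion.

Finally, interior estimates give $D_Xu=D_XU_i+O(\delta)U_i$ on the support of $\zeta_i$. The last claim then follows from the positivity of $\int\zeta_i\otimes Z_i$.
\end{proof}

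\subsection{A network of geodesics}
The centers will lie along a network which comes close to every point of $K\times(0,1]$. Put $D=\ell^3$.

A \emph{fork} is a pair of distinct points of $K$, and its \emph{size} is their distance. Let $\xi$ be a point of a fork of size $R$. Choose $\xi'\in K\cap\overline B(\xi,e^{-D}R)$ as far from $\xi$ as possible, and put $R'=|\xi-\xi'|$. If $R'>0$, we call $\{\xi,\xi'\}$ the \emph{child} of the fork at $\xi$. In either case,
\begin{equation}\label{ann}
d(x)\asymp|x-\xi|\qquad\text{on }\{2R'<|x-\xi|<e^{-D}R/2\}.
\end{equation}
The child and all its descendants lie in $\overline B(\xi,2R')$.

A fork, taken as a \emph{root}, generates a \emph{tree} $\Gamma$ with the following \emph{edges}.
\begin{itemize}
\item The root contributes the geodesic of $\HH$ joining its two points, cut off near each of them at the corresponding height $R'$.
\item Every descendant fork contributes the two vertical segments $\{\xi\}\times(R',R)$, one for each of its points.
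\end{itemize}
Each descendant $\{\xi,\xi'\}$ has a \emph{vertex}, namely the center of the ideal triangle $\xi,\xi',\infty$. Three edges end within distance $C$ of it. Every edge has length at least $D$.

Let $R_\Gamma$ be the size of the root and $K_\Gamma$ the union of all forks of $\Gamma$. Then $\diam K_\Gamma\le2R_\Gamma$. By following the forks from the root to a given point of $K_\Gamma$, we see that $\Gamma$ is at Hausdorff distance at most $C$ from $K_\Gamma\times(0,R_\Gamma]$.

We choose roots one after another. The first has size $1$. Each later root is a fork $\{\xi,\xi'\}$ of largest size subject to
\[
\dist(\xi,K_\Gamma)\ge e^D|\xi-\xi'|\qquad\text{for all earlier trees }\Gamma .
\]
Since $K$ is compact, either the process stops or the sizes decrease to zero.

A \emph{cluster} is a nonempty proper subset $Q\subset K$ with
\[
R_Q:=\dist(Q,K\setminus Q)>e^{\ell^5}\diam Q .
\]
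Two clusters are nested or disjoint. Suppose that each $K_\Gamma$ is either contained in $Q$ or disjoint from it. Then we pick $\xi_Q\in Q$ and add the edge $\{\xi_Q\}\times(\diam Q,R_Q)$, which we call a \emph{bridge}. Here
\begin{equation}\label{ann2}
d(x)\asymp|x-\xi_Q|\qquad\text{on }\{2\diam Q<|x-\xi_Q|<R_Q/2\}.
\end{equation}

After an isometry of $\HH$, an edge takes the form $\gamma(J)$, with $\gamma(s)=(0,e^{-s})$ and $J$ an interval. We call these its \emph{edge coordinates}, and we orient rays so that $\inf J$ is finite. The function $\pi(z)=-\log|z|$ is $1$-Lipschitz on $\HH$. A point is \emph{before} the edge if $\pi\le\inf J+C$, and \emph{after} it if $\pi\ge\sup J-C$.

\begin{lem}\label{net}
\begin{enumerate}
\item[(i)] Different trees are at distance at least $D-C$.
\item[(ii)] Given an edge of a tree, the rest of that tree is before or after it. Given a bridge, the rest of the network is before or after it.
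\item[(iii)] Each endpoint in $\HH$ of a bridge is within distance $CD$ of a tree. Each point of $K\times(0,1]$ is within distance $C\ell^5$ of an edge.
\end{enumerate}
\end{lem}

\begin{proof}
Write $|z-\xi|$ for the Euclidean distance from $z$ to $(\xi,0)$.

(i) Let the later root be $\{\xi,\xi'\}$, of size $R$. Then $|z-\xi|\le CR$ on the later tree and $|z-\xi|\ge ce^DR$ on the earlier one.

(ii) Consider an edge $\{\xi\}\times(R',R)$. The edges descending from it have $|z-\xi|\le CR'$, and all other edges of the tree have $|z-\xi|\ge cR$. For a root edge, use the first inequality at both ends.

Now consider the bridge of $Q$. Trees with $K_\Gamma\subset Q$, and bridges of clusters strictly inside $Q$, have $|z-\xi_Q|\le C\diam Q$. All other trees and bridges have $|z-\xi_Q|\ge cR_Q$.

(iii) Let $\{\xi,\xi'\}$ be any fork, of size $R$. By the maximality of the roots, some tree has $R_\Gamma\ge R$ and $\dist(\xi,K_\Gamma)<e^DR$. So $(\xi,R)$ is within distance $2D+C$ of that tree. This gives the first claim.

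Now let $\xi\in K$ and $t\le1$. If some $\xi'\in K$ has $e^{-\ell^5}t/4\le|\xi-\xi'|\le4t$, the second claim follows as well. Otherwise $Q=K\cap B(\xi,4t)$ is a cluster with $\diam Q\le t\le R_Q$. If $Q$ has a bridge, the bridge passes within distance $C$ of $(\xi,t)$. If not, some $K_\Gamma$ meets both $Q$ and $K\setminus Q$. Then $R_\Gamma\ge t/2$, and $\Gamma$ passes within distance $C$ of $(\xi,t)$.
\end{proof}

\subsection{Balancing the network}

\begin{proof}[Proof of Theorem \ref{steady}]
\emph{Step 1: the parameters.} Consider an edge $\gamma(J)$. Let $\bar\ell=\ell$ if it belongs to a tree, and $\bar\ell=\ell^4$ if it is a bridge. If $J$ is bounded, put $N=\lfloor|J|/\bar\ell\rfloor$ and $\ell_*=|J|/N$. Otherwise put $\ell_*=\bar\ell$. On trees, $N\ge\ell^2$ and $\ell_*=\ell+O(1/\ell)$.

Divide $J$ into \emph{links} $[s_k,s_{k+1}]$ whose lengths $\ell_k$ satisfy $|\ell_k-\ell_*|\le\ell_*/2$. We use $N$ links if $J$ is bounded. We take $s_0=\inf J$, or $s_0=0$ if $J=\R$. At each $s_k$ interior to $J$ place a center, called a \emph{bead},
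\[
z_k=e^{-s_k}(w_k,1),\qquad w_k\in\R^n,\ |w_k|\le1 .
\]
Near each vertex $z^0$ place a center, called a \emph{hub}, at $\exp_{z^0}w$ with $|w|\le1$.

The parameters $\ell_k,w_k,w$ range over a convex set $\mathcal P$ which is compact in the product topology. By Lemma \ref{net}, every choice satisfies (a) and (b). We must find one for which all $\mu_i$ vanish.

Only finitely many centers can ever enter a given bounded subset of $\HH$. So by \eqref{count} the sums over centers converge locally uniformly, and uniformly over $\mathcal P$. Interior estimates, dominated convergence and the uniqueness in Lemma \ref{LS} then show that $u\in C^1_{\rm loc}(\Omega)$ and each $\mathbf c_i$ depend continuously on the parameters.

\emph{Step 2: tensions.} If a link joins two beads, its \emph{tension} is
\begin{equation}\label{tens}
T_k=e^{-a\varrho(z_k,z_{k+1})}=e^{-a\ell_k}(1+|w_k|^2)^{-a}(1+O(\delta)).
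\end{equation}
If $s_0$ is an endpoint of $J$, let $T_0=\sum e^{-a\varrho(z_1,z)}$, summed over the centers $z$ before the edge. For an edge of a tree we count only centers of that tree. Define $T_{N-1}$ in the same way at the other end.

By \eqref{cosh}, for $z$ before the edge and $s\ge s_0$,
\begin{equation}\label{add}
\varrho(\gamma(s),z)=s-s_0+\varrho(\gamma(s_0),z)+O(1),
\end{equation}
and symmetrically at the other end. We bound the end tensions above by \eqref{count}. We bound them below using the adjacent hub or, on a bridge, Lemma \ref{net}(iii). This gives, for all links,
\begin{equation}\label{crude}
|a^{-1}\log T_k+\ell_k|\le C\ \text{ on trees},\qquad|a^{-1}\log T_k+\ell_k|\le CD\ \text{ on bridges}.
\end{equation}

\emph{Step 3: the fixed point map.} In edge coordinates let $X_0=-(y\cdot\partial_y+t\partial_t)$. Define
\[
\hat T_0=T_0,\qquad\hat T_k-\hat T_{k-1}=m_k(X_0).
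\]
Let $\tilde T_k$ be the point of $[T_k/2,2T_k]$ nearest to $\hat T_k$, and put $e_k=-a^{-1}\log\tilde T_k-\ell_k$. Let $\bar e$ be the mean of the $e_k$ if $J$ is bounded, and $\bar e=0$ otherwise.

For a bead, let $M_k\in\R^n$ have the components $m_k(e^{-s_k}\partial_{y_j})$. For a hub $z_i$, define $M$ by $M\cdot v=m_i(X_v)$. Here $X_v$ is the Killing field with $X_v(z^0)=v$ and $\nabla X_v(z^0)=0$. Let $\Pi$ be the nearest point projection onto the closed unit ball. Consider the map
\[
\ell_k\mapsto\ell_*+\bar e-e_k,\qquad w_k\mapsto\Pi(w_k+M_k),\qquad w\mapsto\Pi(w+M).
\]
It is continuous, and it preserves $\sum\ell_k$ on bounded edges. By \eqref{crude} it sends $\mathcal P$ into itself. The Schauder--Tychonoff theorem gives a fixed point, which we use from now on.

On each edge, $\tilde T_k$ has the constant value $T_*=e^{-a(\ell_*+\bar e)}$, so $T_k\asymp T_*$. Moreover, either $M_k=0$, or $|w_k|=1$ and $M_k\cdot w_k>0$. The same alternative holds at the hubs.

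\emph{Step 4: transversal forces.} Use the orthonormal frame $t\partial_y,t\partial_t$ at a bead $z_k$. By \eqref{cosh}, the directions to the earlier beads and to the centers before the edge are $\nu^-+O(\delta)$. The directions to the later beads and to the centers after the edge are $\nu^++O(\delta)$. Here
\[
\nu^-=(0,1),\qquad\nu^+=\frac{(-2w_k,\,|w_k|^2-1)}{1+|w_k|^2}.
\]
By \eqref{add} and \eqref{count}, those of these centers not counted in $T_{k-1}$ or $T_k$ contribute at most $\delta T_*$ in Lemma \ref{force}. On a tree there remain the centers outside that tree. They contribute at most $Ce^{-(a-\alpha)D}\le\delta T_*$. Hence
\begin{equation}\label{beadforce}
m_k(X_0)=T_k-T_{k-1}+O(\delta T_*),\qquad M_k=-\frac{2T_kw_k}{1+|w_k|^2}+O(\delta T_*).
\end{equation}
The alternative of Step 3 now gives $M_k=0$, and then $w_k=O(\delta)$.

\emph{Step 5: longitudinal forces.} An edge can be arbitrarily long, so we must show that the errors in \eqref{beadforce} do not accumulate. In edge coordinates write $x=e^{-s}\vartheta$ and $v=|x|^au$, and consider the Pohozaev integral
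\[
P(s)=\frac1{c_*}\int_{S^{n-1}}\Big(\frac{a^2}2v^2+\frac12|\nabla_\vartheta v|^2-\frac12v_s^2-\frac{v^{p+1}}{p+1}\Big)d\vartheta .
\]
If the region $s'\le s\le s''$ does not meet $K$, then $c_*(P(s'')-P(s'))$ equals the integral of $(-\Delta u-u^p)D_{X_0}u$ over that region.

Call the bead $z_k$ \emph{clean} if $z_{k\pm1}$ are beads and the region $s_{k-1}\le s\le s_{k+1}$ lies in an annulus \eqref{ann} or \eqref{ann2} belonging to the edge. All but at most $CD$ beads of an edge are clean. In the region of a clean bead, $\hat x$ is within distance $C$ of $\gamma(s)$. The multiplier $\mu_k$ is supported in $|s-s_k|\le C$, and no other multiplier is present between the midpoints $\bar s_{k-1},\bar s_k$ of the two adjacent links. Thus
\[
m_k(X_0)=P(\bar s_k)-P(\bar s_{k-1})\qquad\text{for clean beads}.
\]

Let the link $k$ be adjacent to a clean bead, and let $|s-\bar s_k|\le1$. By \eqref{omega}, \eqref{count} and \eqref{add}, we have $u=(1+O(\delta))(U_k+U_{k+1})$ there. That is,
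\[
v=k_n(1+|w_k|^2)^{-a}e^{-a(s-s_k)}+k_ne^{a(s-s_{k+1})}+O(\delta T_*^{1/2}).
\]
By interior estimates this also holds in $C^1$ at $s=\bar s_k$. Substituting, we find $P(\bar s_k)=T_k+O(\delta T_*)$.

Put $P_k=P(\bar s_k)$ for these links and $P_k=T_k$ for the others. Then $m_k(X_0)-(P_k-P_{k-1})$ vanishes at clean beads. At the remaining beads it is $O(\delta T_*)$, by \eqref{beadforce}. Summing, and absorbing the factor $D$ into $\delta$, we get $\hat T_k=T_k+O(\delta T_*)$.

Hence $\hat T_k=\tilde T_k=T_*$ for all $k$, so $m_k(X_0)=0$. By Step 4 and Lemma \ref{force}, $\mu_k=0$ for every bead.

\emph{Step 6: the hubs.} We now know that $T_k=(1+O(\delta))T_*$ for all links. On an edge of a tree, \eqref{tens} gives $e_k=O(\delta)$ except on the end links, where $e_k=O(1)$. So $T_*=e^{-a\ell}(1+O(1/\ell))$ on every such edge.

Consider the hub $z_i$ of a fork $\{\xi,\xi'\}$. Up to errors $O(\delta)$, its three neighboring beads lie in the directions of $\xi$, $\xi'$ and $\infty$. By \eqref{add} and \eqref{count}, the hub accounts for all but a fraction $\delta$ of each of the three adjacent end tensions. All centers other than these three beads contribute at most $\delta e^{-a\ell}$ in Lemma \ref{force}. So, for $|v|\le1$,
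\[
M\cdot v=e^{-a\ell}\big(-\langle X_v,\nabla b\rangle(z_i)+O(1/\ell)\big),
\]
where $b$ is the sum of the Busemann functions of $\xi,\xi',\infty$.

A Busemann function $b_0$ has Hessian $g_\HH-db_0\otimes db_0$, so $b$ is strictly convex. By symmetry its minimum is at $z^0$. Its radial derivative on the unit sphere about $z^0$ is therefore at least a constant $c>0$, which is the same for all ideal triangles. If $|w|=1$, then $X_w(z_i)$ is the outer unit normal of this sphere, and so $M\cdot w<0$. By Step 3 we conclude that $M=0$, and hence $\mu_i=0$.

All multipliers vanish, and we take $V=u$.
\end{proof}

\section{The construction of solutions with prescribed tips}\label{sec-flow}

\begin{thm}\label{exist}
Let $r$ be a tip function. For large $\ell$ there is a type I ancient solution satisfying \eqref{profile}. As $\tau\to-\infty$ it converges, locally uniformly in $\Omega$, to the steady state $V$ of Theorem \ref{steady}.
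\end{thm}

The amplitude of a bubble is an unstable direction of \eqref{eqR}, with growth rate $\kappa=(p-1)/p$. We choose initial data so that the $i$-th bubble has lost a small fraction $\eta$ of its amplitude at the time when $r(y_i,\tau)=t_i$. Barriers then show that it disappears within a bounded time.

\subsection{Weights and barriers}
Constants may now depend on $r$. We average $r$ over $[\tau-1,\tau]$ and divide by the value at $\tau=0$. This replaces $r$ by a comparable tip function which is $C^1$ in $\tau$ and has $r(\cdot,0)=1$.

Define $\cT$ on $\HH$ by $r(y,\cT(y,t))=t$ for $t\le1$, and by $\cT=0$ for $t\ge1$. The bounds on $r$ make $\cT$ Lipschitz for the hyperbolic metric. Put $\beta=(a-\alpha)/4$, and fix $\theta\in(0,\kappa)$ with $\theta\operatorname{Lip}\cT\le\beta$. Set
\[
\tau_i=\cT(z_i),\qquad W_i(\tau)=e^{\theta(\tau-\tau_i)},\qquad W(x,\tau)=e^{\theta(\tau-\cT(\hat x))}.
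\]
Then $e^{-\beta\varrho_i}\le W/W_i\le e^{\beta\varrho_i}$, and
\begin{equation}\label{Wr}
W\le1\ \text{ where }d\ge r,\qquad(r/d)^c\le W\le(r/d)^\beta\ \text{ where }d\le r .
\end{equation}

Write $\Psi[w]=G(d^{-a-2}w)$ and $\Xi_i=\Psi[e^{2\beta\varrho_i}]$. By Lemma \ref{pot}(i), for $w=1,W,W^{-1},e^{2\beta\varrho_i}$ we have
\begin{equation}\label{barr}
\Psi[w]\asymp d^{-a}w,\qquad-\Delta\Psi[w]\ge c_2d^{-2}\Psi[w].
\end{equation}
By \eqref{omega} and \eqref{count},
\begin{equation}\label{Wsum}
\sum_jW_jU_j\le CWd^{-a}\ \text{ in }\Omega,\qquad\sum_{j\ne i}W_jU_j\le\delta W_i\Xi_i\ \text{ in }\Omega_i .
\end{equation}

Fix $\eps_0>0$ with $4p(2\eps_0)^{p-1}\le c_2$ and $2\eps_0\le4^{-a}k_n$. By \eqref{count} there is $R_0$, independent of $\ell$, such that $V\le\eps_0d^{-a}$ outside the union of the \emph{cores}
\[
\cC_i=\{\varrho_i\le R_0\}\subset\Omega_i .
\]
By \eqref{tube} we may also assume that $\cC_i$ contains a ball $B(x_i,ct_i)$. On $\cC_i$ we have $U_i\asymp\Xi_i\asymp d^{-a}$ and $W\asymp W_i$.

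We shall choose a small $\eps_1>0$, then a small $\eta>0$, and then a large $\ell$. Constants $c',C'$ may depend on these choices, but not on the initial time $-m$.

\subsection{The approximating solutions}
Fix an index $o$. Fix also a smooth function $f_0\not\equiv0$, supported in $\cC_o$, with $0\le f_0\le(V/2)^p$. We truncate the reaction term by setting
\[
F(x,u)=\max\big\{\min(u,V+\eps_0d^{-a})^p,\ f_0\big\}.
\]
For $m>-\tau_o$, the set $I=\{i:\tau_i\ge-m\}$ is finite. Take $b\in\R^I$ with $|b_i|\le3\eta W_i(-m)$, and put $b_j=-\eta$ for $j\notin I$. We solve
\begin{equation}\label{ivp}
(u^p)_\tau=\Delta u+F(x,u),\qquad u(\cdot,-m)=\min\Big\{V+\sum_jb_jU_j,\ M_0\,r(\cdot,-m)^{-a}\Big\}.
\end{equation}
Here $M_0=M_0(\ell)$ is so large that the minimum equals its first entry on $\{d\ge r\}$ and on each $\Omega_i$ with $i\in I$. This is possible by \eqref{Wr}.

We regard \eqref{ivp} as a problem on $S^n$. There the initial value is positive and Lipschitz, and $F$ is locally Lipschitz. A fixed small multiple of $Gf_0$ is a positive stationary subsolution lying below the initial value. Since $F\le u^p+f_0$, there is also a spatially constant supersolution for all time. So \eqref{ivp} has a unique positive classical solution on $[-m,\tau_o]$, and it depends continuously on $b$. As $F\le Cd^{-a-2}$, comparison with $C\Psi[1]$ gives
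\begin{equation}\label{crudeu}
u\le Cd^{-a}.
\end{equation}

Since $F(x,V)=V^p$, the difference $\psi=u-V$ solves
\begin{equation}\label{lin}
pu^{p-1}\psi_\tau=\Delta\psi+\mathsf q\,\psi,\qquad0\le\mathsf q\le p(V+\eps_0d^{-a})^{p-1}.
\end{equation}
By \eqref{barr} and the choice of $\eps_0$, the functions $\Psi[1]$, $\Psi[W]$, $W_i\Psi[1]$ and $W_i\Xi_i$ are strict supersolutions of \eqref{lin} outside the cores. For fixed $m$, both $u$ and $V$ are $O(|x|^{-2a})$ at infinity. All our barriers $\Psi[w]$ decay more slowly, so infinity plays no role when we compare with them.

For $\tau_*\in[-m,\tau_o]$ put $\tau_i^*=\min(\tau_i,\tau_*)$. We impose, for all $i\in I$, the two conditions
\begin{gather}
|\psi|\le2\eta W_iU_i\qquad\text{on }\cC_i\times[-m,\tau_i^*],\label{tubecond}\\
\Phi_i(b,\tau_*):=\frac{\psi(x_i,\tau_i^*)}{U_i(x_i)}+\eta W_i(\tau_i^*)=0 .\label{target}
\end{gather}

\begin{lem}[A priori estimate]\label{apriori}
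Given $\eps_1>0$, let $\eta$ be small enough and then $\ell$ large enough, independently of $m,b,\tau_*$. Then \eqref{tubecond} and \eqref{target} imply
\begin{equation}\label{glob}
|\psi|\le CWd^{-a}\qquad\text{on }\Omega\times[-m,\tau_*]
\end{equation}
and, for each $i\in I$,
\begin{equation}\label{fine}
\big|\psi+\eta W_i(\tau_i^*)e^{\kappa(\tau-\tau_i^*)}U_i\big|\le\eps_1\eta W_i\Xi_i\qquad\text{on }\Omega_i\times[-m,\tau_i^*].
\end{equation}
\end{lem}

\begin{proof}
On a core $\cC_j$, \eqref{glob} follows from \eqref{tubecond} if $\tau\le\tau_j$, and from \eqref{crudeu} otherwise. At $\tau=-m$ it follows from \eqref{Wsum} where $d\ge r$, and from \eqref{crudeu} elsewhere. Near $K$ it holds because $W\to\infty$. Comparison with $C\Psi[W]$ proves it everywhere.

In particular $|\psi|\le\delta W_i\Xi_i$ on $\partial\Omega_i$. We compare again, now on $\Omega_i\setminus\cC_i$, using \eqref{tubecond} on $\cC_i$ and \eqref{Wsum} at $\tau=-m$. This gives
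\begin{equation}\label{loc}
|\psi|\le C\eta W_id^{-a}+\delta W_i\Xi_i\qquad\text{on }\Omega_i\times[-m,\tau_i^*].
\end{equation}

Suppose that \eqref{fine} fails at points $(x',\tau')$, along a sequence with $\eta\to0$, $\ell\to\infty$ and $\delta/\eta\to0$. By \eqref{loc}, $\varrho_i(x')$ stays bounded. Move $z_i$ to $(0,1)$ by a similarity, shift $\tau'$ to $0$, and divide $\psi$ by $\eta W_i(\tau')$. Write $U=U_{(0,1)}$. Along a subsequence the following hold.
\begin{itemize}
\item The images of $K$ converge locally to a closed set $K_\infty$, whose distance function $d_\infty$ satisfies \eqref{tube}. The images of $x'$ and $x_i$ converge in $\R^n\setminus K_\infty$.
\item The shifted intervals $[-m,\tau_i^*]$ converge to an interval with endpoints $-\infty\le\tau_-\le0\le\tau_+\le\infty$.
\item Locally uniformly off $K_\infty$, we have $u,V\to U$ and $\mathsf q\to pU^{p-1}$.
\item If $\tau_-$ is finite, the normalized initial values converge to a multiple of $U$, locally smoothly off $K_\infty$. This follows from \eqref{Wsum} and $|\nabla^kU_j|\le C_kd^{-k}U_j$.
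\end{itemize}
By parabolic $L^q$ estimates, which are valid up to the initial time, the normalized $\psi$ converge locally uniformly to a solution of
\[
pU^{p-1}\partial_\tau\psi_\infty=\Delta\psi_\infty+pU^{p-1}\psi_\infty\ \text{ off }K_\infty,\qquad|\psi_\infty|\le Ce^{\theta\tau}d_\infty^{-a}.
\]

Let $Y$ be a spherical harmonic on $S_i$, so that $-\Delta(YU)=\lambda_YU^pY$. We test the equation with $YU$, cut off at $|x|\asymp R$ and at $d_\infty\asymp\epsilon$. By \eqref{tube}, the two cutoffs produce errors $O(R^{-a})$ and $O_R(\epsilon^{a-\alpha})$. Letting $\epsilon\to0$ and then $R\to\infty$, we see that $y(\tau)=\int\psi_\infty U^pY$ satisfies
\[
py'=(p-\lambda_Y)y,\qquad|y|\le C_Ye^{\theta\tau}.
\]
If $Y$ is not constant, then $\lambda_Y\ge p$ and $y\to0$ as $\tau\to\tau_-$. So $y\equiv0$. It follows that $\psi_\infty=A_0e^{\kappa\tau}U$ for a constant $A_0$.

If $\tau_+=\infty$, then $A_0=0$ because $\theta<\kappa$. If $\tau_+<\infty$, then \eqref{target} gives $A_0=-e^{(\theta-\kappa)\tau_+}$. In both cases the left side of \eqref{fine} at $(x',\tau')$ is $o(\eta W_i\Xi_i)$. This is a contradiction.
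\end{proof}

\begin{prop}[Choosing the initial data]\label{shoot}
For every $m>-\tau_o$ there is $b$ such that \eqref{tubecond} and \eqref{target} hold with $\tau_*=\tau_o$.
\end{prop}

\begin{proof}
Let $\mathcal O$ be the set of pairs $(b,\tau_*)$ such that $|b_i|<3\eta W_i(-m)$ and \eqref{tubecond} is strict, for all $i\in I$. It is bounded and relatively open in $\R^I\times[-m,\tau_o]$. By \eqref{Wsum},
\begin{equation}\label{init}
\psi(\cdot,-m)/U_i=b_i+O(\delta\eta W_i(-m))\qquad\text{on }\cC_i .
\end{equation}
Take $\eps_1$ so small that $\eps_1\Xi_i\le U_i/2$ on $\cC_i$. At a zero of $\Phi$ in $\overline{\mathcal O}$, \eqref{fine} gives $|\psi|\le\frac32\eta W_iU_i$ on $\cC_i\times[-m,\tau_i^*]$. Together with \eqref{init}, this shows that the zero lies in $\mathcal O$. So the Brouwer degree of $\Phi(\cdot,\tau_*)$ on the slice of $\mathcal O$ does not depend on $\tau_*$.

At $\tau_*=-m$ the map is affine. Its linear part is within $\delta$ of the identity in the norm $\max|b_i|/W_i(-m)$. Its zero satisfies $b_i=-(1+O(\delta))\eta W_i(-m)$, and so lies in the slice. The degree is therefore $1$.
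\end{proof}

Let $u_m$ be the solution given by Proposition \ref{shoot}.

\begin{lem}[Uniform upper bound]\label{upper}
The function $u_m$ solves \eqref{eqR}, and
\[
u_m\le C'(d+r)^{-a}\ \text{ on }\R^n,\qquad u_m\le C|x|^{-2a}\ \text{ for }|x|\ge C .
\]
\end{lem}

\begin{proof}
Write $u=u_m$. By \eqref{tubecond} we have $u\ge V/2$ on $\cC_o$, so the truncation by $f_0$ is inactive.

\emph{Step 1: a weakened bubble keeps shrinking.} Let $\tau_i^+=\max(\tau_i,-m)\le\tau_o$. For $0\le h_0\le1-\eta/2$ and a small $c_3>0$, put
\[
\bar u=hU_i+2\eps_1\eta\,\Xi_i,\qquad h(\tau)=h_0e^{-c_3\eta(\tau-\tau_i^+)}.
\]
We claim that if $u<\bar u$ on $\Omega_i$ at time $\tau_i^+$, then this persists up to time $\tau_o$. On $\partial\Omega_i$ the inequality follows from \eqref{crudeu}, because $\ell$ is large.

Suppose there is a first interior contact point. At that point put
\[
X=d^aU_i,\qquad Y=2\eps_1\eta\,d^a\Xi_i,\qquad Z=\min(hX+Y,\ d^aV+\eps_0).
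\]
Then $hX+Y\le C$ by \eqref{crudeu}. The equation and \eqref{barr} give
\[
hX^p+c_2Y\le Z^p+pc_3\eta(hX+Y)^p .
\]
We have $hX^p\ge(1+c\eta)(hX)^p$ and, by convexity, $Z^p\le(hX)^p+pZ^{p-1}Y$. Also $(hX+Y)^p\le C((hX)^p+Y)$. For small $c_3$ it follows that
\begin{equation}\label{contact}
c\eta(hX)^p+\tfrac12c_2Y\le pZ^{p-1}Y .
\end{equation}
If $Z\le2\eps_0$, this contradicts the choice of $\eps_0$. If $Z>2\eps_0$, then $d^aV>\eps_0$, so the point lies in $\cC_i$. There $Y\le C\eps_1\eta\le\eps_0$, and hence $hX\ge\eps_0$. Now \eqref{contact} gives $c\eps_0^p\le C\eps_1$, which is false for small $\eps_1$. This proves the claim.

The value $h_0=1-\eta/2$ is always allowed. This follows from \eqref{fine} if $i\in I$, and from $b_i=-\eta$ if $i\notin I$. If $W_i(-m)$ exceeds a suitable $C'$, then $h_0=0$ is allowed, by \eqref{Wr} and $u(\cdot,-m)\le M_0r^{-a}$. Hence $u\le C\eta d^{-a}$ on $\cC_i$ as soon as $W_i(\tau)$ exceeds a larger $C'$. Together with \eqref{tubecond} and \eqref{crudeu}, this shows that on all cores and at all times
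\begin{equation}\label{two}
\psi\le C\eta d^{-a},\qquad u\le(C\eta+C'W^{-1})d^{-a}.
\end{equation}

\emph{Step 2: outside the cores.} Both inequalities in \eqref{two} hold at $\tau=-m$; for the second we use \eqref{Wr} and $\beta\le a$. Both hold near $K$, since $u$ is bounded. Comparison with $C\eta\Psi[1]$ gives the first one on all of $\Omega$.

If $C\eta\le\eps_0$, it follows that $F(x,u)=u^p$ everywhere, and that $u\le2\eps_0d^{-a}$ outside the cores. There $\Psi[1]$ and $\Psi[W^{-1}]$ are then strict supersolutions of the linear equation $pu^{p-1}w_\tau=\Delta w+u^{p-1}w$, which $u$ solves. So the second inequality also holds on all of $\Omega$.

\emph{Step 3: the tips close.} Let $d_1=d+\epsilon r$, where $\epsilon$ is small and independent of $m$. By \eqref{two} and \eqref{Wr}, we have $u\le C\eta d_1^{-a}$ on $\{d=\epsilon r\}$. The same bound holds on $\{d\le\epsilon r\}$ at time $-m$.

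By Lemma \ref{pot}(ii), a function $\bar u=C\eta\,G(d_1^{-a-2})$ dominates $u$ on these two sets, and $|\bar u_\tau|\le C\bar u$. For small $\eta$,
\[
\bar u^p+|(\bar u^p)_\tau|\le C\eta^pd_1^{-a-2}<-\Delta\bar u .
\]
Hence $u\le\bar u$ on $\{d\le\epsilon r\}$. With \eqref{crudeu} this gives the first bound of the lemma.

For the second, fix $R\ge2$ so large that $B(0,R/2)$ contains all cores. On $|x|=R$ we have $u\le2\eps_0d^{-a}\le U_{(0,R)}$. Since $\sum t_j^a\le C$, for large $R$ we also have $u(\cdot,-m)\le C|x|^{-2a}\le U_{(0,R)}$ on $|x|\ge R$. Comparison on this spherical cap gives $u\le U_{(0,R)}$ there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
\emph{Passing to the limit.} On $S^n$, and locally uniformly in time, the $u_m$ are bounded above by Lemma \ref{upper} and below by a multiple of $Gf_0$. A subsequence therefore converges smoothly to a positive ancient solution $u$ on $S^n\times(-\infty,\tau_o]$. It inherits Lemma \ref{upper}, \eqref{tubecond} and \eqref{glob}. By \eqref{glob}, $u\to V$ as $\tau\to-\infty$.

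\emph{The lower bound.} Along \eqref{YF} we have $R_t=(n-1)\Delta R+R^2$, so a compact ancient solution has $R\ge0$. Thus $u$ is superharmonic on $\R^n$. For $\tau\le\tau_i$ we have $u\ge U_i/2$ on $B(x_i,ct_i)$, and hence $u\ge cU_i$ everywhere.

Given $(x,\tau)$, let $t=C'(d(x)+r(x,\tau))$ with $C'$ large. Suppose $t\le1$. By Theorem \ref{steady}(b) there is a center $z_i$ within distance $C\ell^5$ of $(x,t)$, and
\[
\tau_i\ge\cT(x,t)-C\ell^5\ge\tau+c\log C'-C\ell^5\ge\tau .
\]
So $u(x,\tau)\ge cU_i(x)\ge c't^{-a}$. If $t>1$ we use $u\ge cU_o$. Returning to the sphere, we obtain \eqref{profile}.

\emph{The curvature bound.} Fix $(x,\tau)$ and put $\rho_0=\rho(x,\tau)$. By \eqref{profile}, $\rho\asymp\rho_0$ on $B(x,c'\rho_0)\times[\tau-1,\tau]$. In normal coordinates dilated by $1/\rho_0$, the function $\rho_0^au$ is bounded above and below, and it solves a uniformly parabolic equation. The Krylov--Safonov and Schauder estimates bound its first two derivatives at the center. So $u^{p-1}g_{S^n}$ has uniformly bounded curvature, which is the type I condition.
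\end{proof}

\section{The geometry of type I ancient solutions}\label{sec-geom}

Now let $u$ be any type I ancient solution of \eqref{eqS}, with $T$ its extinction time. We consider $\tau\le0$. Balls and distances are those of $S^n$, and constants may depend on $u$.

\begin{thm}\label{geom}
We have
\begin{equation}\label{lip}
\rho+|\nabla\rho|+|\partial_\tau\log\rho|\le C,\qquad\rho(x,\tau')\le C\rho(x,\tau)\ \text{ for }\tau'\le\tau .
\end{equation}
If the solution is not a contracting sphere, then its blow-up set $K$ is admissible. In that case, for each $(x,\tau)$ there is $\xi\in K$ with
\begin{equation}\label{active}
\dist(x,\xi)\le C\rho(x,\tau),\qquad\rho(\xi,\tau-s)\le Ce^{-cs}\rho(x,\tau)\ \text{ for all }s\ge0 .
\end{equation}
\end{thm}

\begin{lem}\label{morrey}
For $R\le1$ we have $\int_{B(x,R)}u^p\le CR^a$.
\end{lem}

\begin{proof}
The conformal factor $\bar u$ of $g(t)$ solves $(\bar u^p)_t=-p(n-1)L\bar u$. Take a cutoff $\phi$ which equals $1$ on $B(x,R)$, is supported in $B(x,2R)$, and satisfies $|L\phi|\le CR^{-2}\phi^{1/p}$. Let $y=\int\bar u^p\phi$. H\"older's inequality gives $|y'|\le CR^{-2+n(p-1)/p}y^{1/p}$. Since $y\to0$ as $t\to T$, integration gives $y\le C(T-t)^{p/(p-1)}R^a$.
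\end{proof}

For a ball $B$, let $\iota_B$ be the conformal inversion in $\partial B$, and put $\rho_B=(\rho\circ\iota_B)/|d\iota_B|$. We call $B$ \emph{good} if $\rho\le\rho_B$ outside $B$. We use four facts about good balls.
\begin{enumerate}
\item[(G1)] A good ball stays good at later times.
\item[(G2)] If $B(x,R)$ is good, the outer normal derivative of $\log\rho$ on its boundary is at most $\cot R$. For a Euclidean ball and the Euclidean scale function, the bound is $1/R$.
\item[(G3)] If $\rho+|\nabla\rho|\le C$, then $B(x,R)$ is good for $R\le c\rho(x)$.
\item[(G4)] Let $\rho_k\to\rho_\infty$ uniformly on $S^n$ and in $C^1$ near $\partial B$, where $B=B(x,R)$. Suppose that $(\rho_\infty)_B-\rho_\infty$ is positive outside $\overline B$ and has nonzero normal derivative on $\partial B$. Then there is $\epsilon>0$ such that $B(x,R')$ is good for $\rho_k$ whenever $|R'-R|<\epsilon$ and $k$ is large.
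\end{enumerate}

Fact (G1) is the comparison principle, since $\rho_B^{-a}$ solves \eqref{eqS} and equals $u$ on $\partial B$. Fact (G4) follows by continuity.

For (G2) and (G3), let $\vartheta$ be the distance from $x$. Put $s=\log\tan(\vartheta/2)$, $s_0=\log\tan(R/2)$ and $H=\rho\cosh s=\rho/\sin\vartheta$. The ball is good exactly when $H(s)\le H(2s_0-s)$ for $s\ge s_0$ along every meridian. Differentiating at $s_0$ gives (G2).

Under the hypothesis of (G3), $H$ decreases and $\rho\ge\rho(x)/2$ on some region $\vartheta\le c_4\rho(x)$. Beyond this region $\rho\le C\vartheta$, so $H\le C\max(1,e^s)$. On the other hand, if $R\le c_4\rho(x)$ and $s_0\le0$, then $H(2s_0-s)\ge\frac14\rho(x)e^{-s_0}\max(1,e^s)$ for $s\ge s_0$. This proves (G3).

\begin{lem}[Bounds for the scale function]\label{bounds}
The estimates \eqref{lip} hold.
\end{lem}

\begin{proof}
The scalar curvature of $\rho^{-2}g_{S^n}$ is bounded, so $|\partial_\tau\log\rho|\le C$. The bound on its Schouten tensor reads
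\begin{equation}\label{schouten}
\big|\rho\nabla^2\rho+\tfrac12(\rho^2-|\nabla\rho|^2)g_{S^n}\big|\le C .
\end{equation}
At a maximum point of $|\nabla\rho|$ this gives $|\nabla\rho|^2\le\rho^2+C$. For the first estimate it is therefore enough to bound $\rho$.

Suppose that $A_k=\max\rho(\cdot,\tau_k)\to\infty$. A subsequence of $\rho(\cdot,\tau_k)/A_k$ converges uniformly to a function $\rho_\infty$, which takes its maximum $1$ at some point $x$. By \eqref{schouten}, the convergence is in $C^2_{\rm loc}$ on $\{\rho_\infty>0\}$, and the tensor in \eqref{schouten} vanishes for $\rho_\infty$. Along each geodesic from $x$ this is an ODE for $(\rho_\infty,\nabla\rho_\infty)$. Its solution is $\rho_\infty=\cos^2(\vartheta/2)$.

This is the scale function of the flat metric, and (G4) applies to $B(x,R)$ for every $R<\pi$. By (G1), all these balls are good at time $0$. Evaluating at the antipode gives $\rho(-x,0)\le\cot^2(R/2)\rho(x,0)$, which is false for $R$ near $\pi$. So $\rho$ is bounded.

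Now let $\tau'\le\tau$ and $R=c\rho(x,\tau')$. By (G3), all balls of radius $R$ centered in $B(x,2R)$ are good at time $\tau'$, and hence at time $\tau$. By (G2), $|\nabla\log\rho(\cdot,\tau)|\le1/R$ on $B(x,R)$. Lemma \ref{morrey} then gives $\rho(x,\tau)^{-a-2}R^n\le CR^a$, that is, $\rho(x,\tau)\ge cR$.
\end{proof}

By \eqref{lip}, $K$ is the zero set of the Lipschitz function $\inf_\tau\rho$, so it is closed. Moreover $\rho\to0$ on $K$ as $\tau\to-\infty$.

\begin{lem}[A Liouville property]\label{liou}
Let $\tilde u$ be a positive solution of \eqref{eqS} on $(S^n\setminus\{\xi\})\times(-\infty,0]$. Suppose that its scale function satisfies $|\nabla\tilde\rho|\le C$, extends by $\tilde\rho(\xi,\cdot)=0$, and has $\inf_\tau\tilde\rho(x,\tau)>0$ for $x\ne\xi$. Then $\int\tilde u^p=\infty$ at every time.
\end{lem}

\begin{proof}
Since $\tilde u\to\infty$ at $\xi$, uniformly in time, (G1) holds for balls whose closure avoids $\xi$. Fix $x\ne\xi$. Let $R_*$ be the supremum of the $R<\dist(x,\xi)$ such that all $B(x,R')$ with $R'\le R$ are good at all times. By (G3), $R_*>0$.

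Suppose that $R_*<\dist(x,\xi)$, and put $B=B(x,R_*)$. For some $\tau_k\to-\infty$, the functions $\tilde\rho(\cdot,\tau_k+\cdot)$ converge to a limit $\rho_\infty$. The convergence is uniform on $S^n\times[-1,0]$ and smooth away from $\xi$. The ball $B$ is good for $\rho_\infty$, and the inequality is strict near $\xi$.

The strong maximum principle and Hopf's lemma show that (G4) applies to $\rho_\infty(\cdot,0)$. So there is $\epsilon>0$ such that all $B(x,R)$ with $|R-R_*|<\epsilon$ are good at time $\tau_k$, for all large $k$. By (G1) they are good at all times. This contradicts the definition of $R_*$.

Thus every ball whose closure avoids $\xi$ is good. Project stereographically from $\xi$ and apply (G2) with $R\to\infty$. The Euclidean scale function is then constant in space. Hence $\tilde u\asymp\dist(\cdot,\xi)^{2-n}$ at each time, and $\tilde u^p$ is not integrable.
\end{proof}

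\begin{proof}[Proof of Theorem \ref{geom}]
In view of Lemma \ref{bounds}, three points remain.

\emph{Step 1: the number of tips.} Suppose $K=\emptyset$. Then $u\asymp1$, with bounds on all derivatives. The energy $\int(\frac12uLu-\frac1{p+1}u^{p+1})$ is bounded and has derivative $-p\int u^{p-1}u_\tau^2$. So along some sequence $\tau_k\to-\infty$, $u$ converges to a positive steady state.

By Obata's theorem \cite{Ob} this steady state is round, so it minimizes the Yamabe quotient. The quotient does not increase along the flow, and so it is minimal at all times. The solution is therefore a contracting sphere.

Suppose $K=\{\xi\}$. Then a limit of $u(\cdot,\tau_k+\cdot)$ with $\tau_k\to-\infty$ satisfies the hypotheses of Lemma \ref{liou}. This contradicts Lemma \ref{morrey}. From now on $K$ has at least two points.

\emph{Step 2: the dimension.} Let $d=\dist(\cdot,K)$. By \eqref{lip}, $\limsup_{\tau\to-\infty}\rho\le Cd$. Lemma \ref{morrey} and Fatou's lemma give $\int_{B(x,R)}d^{a-n}\le CR^a$.

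For $R\le1/2$, let $N(s)$ be the largest size of an $s$-separated subset of $K\cap B(x,R)$. Then $N(s)s^n\le C|B(x,2R)\cap\{d<s\}|$ for $s\le R$. Therefore
\[
\int_0^RN(s)s^a\,\frac{ds}s\le CR^a .
\]
So there is $\epsilon>0$, independent of $x$ and $R$, such that $N(s)s^a\le R^a/2$ for some $s\in[\epsilon R,R/2]$.

Choose $\alpha\in(0,a)$ with $\epsilon^{\alpha-a}\le2$. Then $K\cap B(x,R)$ is covered by balls of radius $s$ whose radii, raised to the power $\alpha$, sum to at most $R^\alpha$. Given $R'<R$, repeat this for each ball of radius greater than $R'$. We end with radii in $[\epsilon R',R']$, and so with at most $\epsilon^{-\alpha}(R/R')^\alpha$ balls. Hence $\dim_AK\le\alpha<a$.

\emph{Step 3: the tips move.} We claim that there is $A$ with the following property. For each $(x,\tau)$, some $x'\in B(x,A\rho(x,\tau))$ has $\rho(x',\tau-A)\le\frac12\rho(x,\tau)$.

If not, there are points $(x_k,\tau_k)$ at which this fails with $A=k$. Put $\rho_k=\rho(x_k,\tau_k)$. By \eqref{lip},
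\[
c\rho_k\le\rho\le C(\rho_k+\dist(\cdot,x_k))\qquad\text{on }B(x_k,k\rho_k)\times[\tau_k-k,\tau_k].
\]
Since $K\ne\emptyset$, this forces $\rho_k\to0$. Dilate by $1/\rho_k$ about $x_k$, shift $\tau_k$ to $0$, and pass to a limit. We obtain an ancient solution $\tilde u$ of \eqref{eqR} on $\R^n$ with
\[
c\le\tilde\rho\le C(1+|x|),\qquad|\nabla\tilde\rho|\le C,\qquad\int_{B(0,R)}\tilde u^p\le CR^a\ \text{ for all }R .
\]
Its lift to $S^n$ has scale function $2\tilde\rho/(1+|x|^2)$, and it satisfies the hypotheses of Lemma \ref{liou} with $\xi=\infty$. But the integral of the $p$-th power of the lift is at most $C\int\tilde u^p(1+|x|)^{-2a}<\infty$. This contradiction proves the claim.

Iterating the claim gives points $x_0=x,x_1,\dots$ with
\[
\rho(x_k,\tau-kA)\le2^{-k}\rho(x,\tau),\qquad\dist(x_k,x_{k+1})\le A2^{-k}\rho(x,\tau).
\]
By \eqref{lip}, their limit $\xi$ satisfies \eqref{active}. In particular $\xi\in K$.
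\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (i) is Theorem \ref{exist}. In part (ii), $K$ is admissible by Theorem \ref{geom}. Suppose $K$ is finite, $x\in K$ and $\tau\ll0$. Then the point $\xi$ in \eqref{active} must be $x$, so \eqref{nowait} holds.

Clearly \eqref{profile} implies \eqref{nowait}. Conversely, assume \eqref{nowait}; by \eqref{lip} it then holds for all $\tau\le0$. With the same $c$, put
\[
r(x,\tau)=\min_{\tau\le\tau'\le0}e^{c(\tau-\tau')}\rho(x,\tau').
\]
By \eqref{lip} this is a tip function. We have $r\le\rho$, and $r\ge\rho/C$ on $K$. Both functions are Lipschitz in $x$, so $\rho\le C(\dist(\cdot,K)+r)$. The reverse inequality holds because \eqref{active} gives $\dist(\cdot,K)\le C\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{vol}]
Put $v(s)=\int_{S^n}\rho(\cdot,-s)^{-n}$, so that $\Vol(g(t))\asymp|t|^{n/2}v(-\tau)$. By \eqref{lip}, $\log v$ is Lipschitz. The class of functions in the theorem is invariant under dilations of the variable. So it suffices to characterize $v$. Constant functions are given by the contracting spheres, and we now assume $K\ne\emptyset$.

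\emph{Step 1: linear growth.} If $K$ is finite, \eqref{profile} gives $v(s)\asymp1+s$. If $K$ contains $k$ points, apply \eqref{active} to them at a very negative time. We obtain $k$ distinct points at which $\rho(\cdot,-s)=O(e^{-cs})$. Since $\rho$ is Lipschitz, $\liminf v(s)/s\ge ck$ with $c$ independent of $k$. So $v(s)/s\to\infty$ if $K$ is infinite.

\emph{Step 2: convexity.} Let $0\le s_0<s_1<s_2$, and write $\rho_j=\rho(\cdot,-s_j)$. Give $S^n\times(0,\infty)$ the measure $d\mathfrak m=nR^{-n-1}dx\,dR$. For a large constant $A$ consider
\[
\mathcal E_1=\{(x,R):\rho_1(x)\le R\le\rho_0(x)/A\},\qquad\mathcal E_2=\{(x',R'):\rho_2(x')\le R'\}.
\]
Then $\mathfrak m(\mathcal E_1)\ge v(s_1)-A^nv(s_0)$ and $\mathfrak m(\mathcal E_2)=v(s_2)$. Call $(x,R)\in\mathcal E_1$ and $(x',R')\in\mathcal E_2$ \emph{related} if $\dist(x,x')\le C_1R$. Here $C_1$ is large and independent of $A$.

Given $(x,R)\in\mathcal E_1$, take $\xi$ from \eqref{active} at time $-s_1$. Every $(x',R')$ with
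\[
2Ce^{-c(s_2-s_1)}R\le R'\le2CR,\qquad\dist(x',\xi)\le c_5R',
\]
lies in $\mathcal E_2$ and is related to $(x,R)$, if $c_5$ is small. These points have measure at least $c(s_2-s_1)$.

Given $(x',R')\in\mathcal E_2$, every related $(x,R)$ has $\rho_1(x')\le C_2R$ and $\rho_0(x')\ge(A-C_2)R$, with $C_2$ independent of $A$. Take $A=2C_2$. Then $\rho_1(x')\le C_2R\le\rho_0(x')$, so by \eqref{lip} the related points have measure at most $C(s_1-s_0)$. Fubini's theorem gives
\[
v(s_1)\le Cv(s_0)+C\,\frac{s_1-s_0}{s_2-s_1}\,v(s_2).
\]

Write $s_1=(1-\lambda)s_0+\lambda s_2$. We use the last inequality if $\lambda\le\frac12$, and $v(s_1)\le Cv(s_2)$ otherwise. In both cases
\[
v(s_1)\le C\big((1-\lambda)v(s_0)+\lambda v(s_2)\big).
\]
So $v$ is comparable to its convex envelope $f_1$. This envelope tends to infinity, hence is eventually increasing. Finally $f_1'(s)\le f_1(s+1)\le Cf_1(s)$.

\emph{Step 3: realization.} Let $f$ be positive, nondecreasing, convex and unbounded on $[0,\infty)$, with $f'\le(A-1)f$. Put
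\[
\tilde f(s)=\int_0^\infty e^{-As'}f(s+s')\,ds' .
\]
Then $\tilde f\asymp f$, $\tilde f'>0$ and $0\le\tilde f''=A\tilde f'-f'\le A\tilde f'$. Let $h=(\log2)/A$ and
\[
k_j=\big\lfloor\log_2(\tilde f'(jh)/\tilde f'(0))\big\rfloor,
\]
so that $k_j-k_{j-1}\in\{0,1\}$. Choose $b\ge3$ with $\log2/\log b<a$.

Let $K\subset\R\subset\R^n\subset S^n$ consist of the sums $\sum_{j\ge0}\epsilon_jb^{-j}$ with $\epsilon_j\in\{0,1\}$, where $\epsilon_j=0$ whenever $j\ge1$ and $k_j=k_{j-1}$. This set is admissible, and its $b^{-j}$-neighborhood has measure comparable to $2^{k_j}b^{-jn}$. Theorem \ref{main}(i), with $r=b^{\tau/h}$, gives a type I solution for which
\[
v(s)\asymp\sum_{0\le j\le s/h}2^{k_j}\asymp\tilde f(s)\asymp f(s).\qedhere
\]
\end{proof}

\end{document}
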